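\documentclass{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\T}{\mathbb T}
\newcommand{\e}{\varepsilon}
\newcommand{\pa}{\partial}
\newcommand{\FF}{\mathcal F}
\newcommand{\EE}{\mathcal E}
\newcommand{\LL}{\mathcal L}
\newcommand{\fsg}{f^{\mathrm{sg}}}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Rp}{Re}
\DeclareMathOperator{\Ip}{Im}

\begin{document}

\title[Non-existence of Klein-Gordon breathers]{Non-existence of breathers of nonlinear Klein-Gordon equations via analytic continuation in the frequency}
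\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Gomide, Guardia, Seara and Zeng proved that a Klein-Gordon equation with a generic odd analytic nonlinearity has no small single-bump breathers. We prove this for every odd polynomial nonlinearity. Within a class of nonlinearities which contains the sine, we show that the sine-Gordon equation is the only exception. In general, the possible exceptions are determined by finitely many Taylor coefficients.

The proofs start from a dichotomy: a sequence of small single-bump breathers always belongs to a family which is holomorphic in the frequency across the edge of the continuous spectrum. Such families are excluded by global bifurcation for an elliptic equation and by a $p$-adic argument. We also prove that, for a residual and prevalent set of nonlinearities, there is no breather of any amplitude, frequency or number of bumps.
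\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A breather of a nonlinear wave equation is a solution which oscillates periodically in time and stays localized in space. The sine-Gordon equation $\pa_t^2u-\pa_x^2u+\sin u=0$ has the breathers
\[
4\arctan\Big(\frac m\omega\,\frac{\sin\omega t}{\cosh mx}\Big),\qquad m^2+\omega^2=1,
\]
which become arbitrarily small as $m\to0$. It has long been suspected that no other analytic Klein-Gordon equation on the line behaves in this way. The obstruction is exponentially small in the amplitude, which makes it hard to detect for a given equation.

\subsection{Non-existence of breathers}

As in \cite{GGSZ}, we consider
\begin{equation}\label{KG}
\pa_t^2u-\pa_x^2u+g(u)=0,\qquad g(u)=u-\tfrac13u^3-f(u),
\end{equation}
with $f$ in the Banach space
\[
\FF_r=\Big\{f(u)=\sum_{k\ge2}f_ku^{2k+1}:\ f_k\in\R,\ \|f\|_r=\sum_{k\ge2}|f_k|r^{2k+1}<\infty\Big\}.
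\]
We write $\fsg$ for the nonlinearity corresponding to $g(u)=\sin(\sqrt2u)/\sqrt2$.

A \emph{breather} of frequency $\omega>0$ is a solution with values in $(-r,r)$ which is $2\pi/\omega$-periodic and non-constant in $t$, and for which $x\mapsto(u,\pa_xu)\in H^1_t\times L^2_t$ is continuous and tends to $0$ as $|x|\to\infty$. Let $\|\cdot\|_{\ell_1}$ be the sum of the moduli of the Fourier coefficients in time. Given $\sigma\in(0,1)$, a breather is \emph{$\sigma$-single-bump} if there are no $x_1<\dots<x_5$ with
\[
\max_{j=1,3,5}\|u(x_j,\cdot)\|_{\ell_1}\le\sigma\min_{j=2,4}\|u(x_j,\cdot)\|_{\ell_1}.
\]

\begin{definition}
A nonlinearity $f\in\FF_r$ is \emph{exceptional} if, for some $\sigma\in(0,1)$ and every $\rho>0$, equation \eqref{KG} has a $\sigma$-single-bump breather, of some frequency $\omega$, such that
\begin{equation}\label{small}
\sup_x\|u(x,\cdot)\|_{\ell_1}\le\rho\min\{1,\omega^{1/2}\}.
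\end{equation}
The set of exceptional nonlinearities is denoted by $\EE$.
\end{definition}

Clearly $\fsg\in\EE$. The main theorem of Gomide, Guardia, Seara and Zeng \cite{GGSZ} places $\EE$ inside the zero set of one non-constant analytic function $C_{\rm in}:\FF_r\to\C$, the Stokes constant. This imposes two real conditions on $f$, and no closed formula for $C_{\rm in}$ is known.

To state our first result, put $h(w)=-ig(iw)=w+\frac13w^3+\cdots$ and consider the following hypothesis.
\begin{itemize}
\item[(H)] The function $h$ extends analytically to $\R$, and $h(w)/w$ increases to $+\infty$ on $(0,\infty)$. Moreover, for some $\alpha\ge0$ and $c>0$, one has $ce^{\alpha w}\le h(w)\le e^{(\alpha+o(1))w}$ as $w\to+\infty$.
\end{itemize}

\begin{theorem}\label{T:main}
Fix $r>0$.
\begin{enumerate}
\item The set $\EE$ contains no polynomial.
\item The only element of $\EE$ which satisfies {\rm(H)} is $\fsg$. If $r$ is large enough, $\fsg$ is an isolated point of $\EE$.
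\item For every $B>0$ there is $K$ such that two elements of the closure $\overline\EE$ which have norm less than $B$ and the same Taylor polynomial of degree $K$ are equal. Moreover, $\overline\EE$ meets every line through $0$ in a discrete set.
\end{enumerate}
\end{theorem}

We add three comments.
\begin{enumerate}
\item Item (1) includes the cubic equation $f=0$ and the $\phi^6$ models. Hypothesis (H) holds for all finite sums $g(u)=\sum c_j\sin(b_ju)$ with $b_j,c_j>0$, so item (2) covers the corresponding multiple sine-Gordon equations.
\item Item (3) implies that $\FF_r\setminus\overline\EE$ is open and dense, as in \cite{GGSZ}. It replaces the two conditions $C_{\rm in}=0$ by conditions which fix all but finitely many coefficients of $f$.
\item The natural conjecture is that $\EE=\{\fsg\}$. We do not prove it in this generality. Nor do we claim that $C_{\rm in}\ne0$ for the nonlinearities above: the argument does not use this constant.
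\end{enumerate}

The second result removes the smallness, single-bump and oddness assumptions, for generic nonlinearities. Recall that a set is \emph{prevalent} if its complement is Haar null \cite{HSY}.

\begin{theorem}\label{T:generic}
For $f$ in a residual and prevalent subset of $\FF_r$, equation \eqref{KG} has no breather.

More generally, let $0<r\le\infty$ and let $\mathcal X$ be a separable Banach space continuously embedded in $C^2(-r,r)$. Assume that $u^5,u^7,\ldots$ belong to $\mathcal X$ and that $f(0)=f'(0)=0$ for all $f\in\mathcal X$. Then, for $f$ in a residual and prevalent subset of $\mathcal X$, there is no breather which decays exponentially in $H^1_t\times L^2_t$.
\end{theorem}

We do not know whether these subsets contain open dense sets.

Let us describe the earlier work. Segur and Kruskal \cite{SK} found the exponentially small obstruction by formal asymptotics. Their $\phi^4$ model is not odd, and Theorem \ref{T:main} does not apply to it. Denzler \cite{D93,D95} and Birnir, McKean and Weinstein \cite{BMW} proved, by first and second order perturbation theory, that the sine-Gordon family does not persist under nontrivial analytic deformations. Analytic dependence on the frequency already plays a role there. Kichenassamy \cite{Ki} showed that only the sine-Gordon equation has breathers given by a series which converges for complex amplitude parameters in a disc of radius larger than $1/\sqrt2$. We use his formal series and his observation on its poles, but we assume no dependence on a parameter. Small breathers which are odd in $x$ were excluded in \cite{KMM}. More recently, Kowalczyk and Martel \cite{KM} showed that suitable sequences of small breathers, if they exist, split into finitely many bumps of sine-Gordon type.

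\subsection{Holomorphic families and resonances}

Set $s=\e^2$, $\omega=(1+s)^{-1/2}$, $\tau=\omega t$ and $y=\e\omega x$. Then \eqref{KG} becomes
\begin{equation}\label{KGs}
s\,\pa_y^2u-\pa_\tau^2u=(1+s)g(u).
\end{equation}
Let $\Pi_n$ denote the coefficient of $\sin n\tau$, and put $N(u)=g(u)-u$ and $v^h(y)=2\sqrt2\sech y$. Let $\mathcal H\subset H^1(\T)$ be the closed span of the $\sin n\tau$ with $n$ odd. We denote by $X_\beta$ the space of even continuous maps $v:\R\to\mathcal H$ with $\sup_y e^{\beta|y|}\|v(y)\|_{\mathcal H}<\infty$. Theorem \ref{T:main} rests on the following dichotomy.

\begin{theorem}\label{T:family}
A nonlinearity $f\in\FF_r$ is exceptional if and only if there is a holomorphic map $s\mapsto V_s$, from a disc $|s|<\delta$ to the complexification of $X_1$, such that $V_0=v^h\sin\tau$, $V_s$ is real for real $s$, and $\sqrt s\,V_s$ solves \eqref{KGs}. This map can be chosen so that, for $y\ge2$, $V_s$ is a convergent series in odd powers of $e^{-y}$ with coefficients holomorphic in $s$.
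\end{theorem}

Following \cite{Ki}, consider the formal solution of \eqref{KGs}
\[
U=\sum_{k\text{ odd}}U_k(\tau)e^{-ky},\qquad U_1=\sin\tau,\qquad U_k=\sum_{n\le k,\ n\text{ odd}}U_{k,n}(s)\sin n\tau .
\]
Let $N_{k,n}$ be the coefficient of $e^{-ky}\sin n\tau$ in $N(U)$. It involves only $U_1,\dots,U_{k-2}$, and
\begin{equation}\label{rec}
\big(s(k^2-1)+n^2-1\big)U_{k,n}=(1+s)N_{k,n}.
\end{equation}
Thus $U_{k,n}$ is rational in $s$. For $s>0$ and $k\ge3$ the divisors are at least $8s$, so the series converges for large $\Rp y$ by the method of majorants.

\begin{corollary}\label{C:poles}
If $f\in\EE$, there is $\delta>0$ such that no $U_{k,n}$ has a pole in $0<|s|<\delta$.
\end{corollary}

\begin{proof}
The coefficient of $e^{-y}$ in $V_s$ is $\mathsf a(s)\sin\tau$, with $\mathsf a(0)\neq0$. By uniqueness in \eqref{rec} for $s>0$, the coefficient of $e^{-ky}$ is $s^{(k-1)/2}\mathsf a(s)^kU_k$. This coefficient is holomorphic in $s$.
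\end{proof}

For odd $k\ge5$, no divisor of order $3,\dots,k-2$ vanishes at $s=-8/(k^2-1)$. We may therefore define
\begin{equation}\label{Ak}
\mathcal A_k(f)=N_{k,3}\Big(\frac{-8}{k^2-1}\Big)=\Pi_3[\sin^k\tau]\,g_k+(\text{a polynomial in }g_3,\dots,g_{k-2}),
\end{equation}
where $g=\sum g_ku^k$. For instance, $\mathcal A_5=\frac5{16}(\frac1{30}-g_5)$. Since $\Pi_3[\sin^k\tau]\ne0$, the equations $\mathcal A_k=0$ for all $k\ge5$ determine $f$. This is the observation of \cite{Ki}.

Corollary \ref{C:poles} gives these equations only for large $k$. We overcome this in two ways. Under (H), we continue $V_s$ along the negative axis, where \eqref{KGs} is elliptic, and reach every resonance in \eqref{Ak}. For polynomials, we use resonances which are close to $s=0$ in the usual sense and close to $s=\infty$ in the $p$-adic sense.

\medskip
\noindent\textbf{Structure of the paper.} Theorem \ref{T:family} is proved in Section \ref{S:family}. Items (2) and (3) of Theorem \ref{T:main} are proved in Section \ref{S:elliptic}, and item (1) in Section \ref{S:poly}. Section \ref{S:generic}, which is independent of these, contains the proof of Theorem \ref{T:generic}. Auxiliary notation is local to each section.

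\section{The holomorphic family: Proof of Theorem \ref{T:family}}\label{S:family}

If $V_s$ exists, then $\|V_s(y)\|_{\ell_1}=(1+O(s))\|V_0(y)\|_{\ell_1}$ uniformly in $y$. For small $s>0$ this gives small single-bump breathers. From now on we assume that $f\in\EE$.

\subsection{Complex extension of the breathers}

We use two facts from \cite[Theorems 1.3, 2.1 and 3.1, and Section 10.1]{GGSZ}.

\begin{itemize}
\item[(G1)] For small $\e>0$, the stable manifold of $0$ for \eqref{KGs} in the space of odd functions of $\tau$ is one-dimensional. One branch is a solution $u_\e$ which contains only odd harmonics and satisfies $\pa_y\Pi_1u_\e(0)=0$. As $\e\to0$, $u_\e/\e\to v^h\sin\tau$ in $\ell_1$, uniformly on each half-line $y\ge-y_0$. There are $b,\kappa_0>0$ such that $u_\e$ is holomorphic on
\[
D_\e=\{|\Ip y|\le b\Rp y+\pi/2-\kappa_0\e\}.
\]
On this set, $\|u_\e-\e\omega v^h\sin\tau\|_{\ell_1}$ is $O(\e^3|y^2+\pi^2/4|^{-3})$ for $|\Rp y|\le1$, and $O(\e^3|\sech y|)$ for $|\Rp y|>1$.
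\item[(G2)] For every $\e_0>0$ there is $\rho>0$ with the following property. Each breather satisfying \eqref{small}, written in the variables of \eqref{KGs} for a suitable $\e\le\e_0$, is a translate in $(y,\tau)$ both of $u_\e(y,\tau)$ and of $u_\e(-y,\tau)$.
\end{itemize}

\begin{lemma}\label{L:ext}
Along a sequence $\e_j\to0$, the function $u_\e$ extends holomorphically to the complement of discs of radius $C\e$ about the points of $i\pi(\Z+\frac12)$. It satisfies $u_\e(-y)=u_\e(y)$ and $u_\e(y+i\pi)=-u_\e(y)$.
\end{lemma}

\begin{proof}
By (G2), along a sequence $\e\to0$ the solution $u_\e$ is a $\sigma$-single-bump breather, and $u_\e(y,\tau)=u_\e(-2L-y,\tau+\theta)$ for some $L$ and $\theta$. The first harmonic shows that $\theta\in\pi\Z$. Hence $u_\e(y)=\pm u_\e(-2L-y)$.

By (G1), $L$ is bounded below. If $L\to+\infty$, there are equal peaks at $0$ and $-2L$, and a trough at $-y_0$ for a large fixed $y_0$. This is excluded, so $L$ is bounded. Passing to the limit shows that the sign is $+$ and that $L\to0$. Now $\Pi_1u_\e$ has critical points at $0$ and $-2L$, and by Cauchy estimates it is strictly concave on a fixed neighborhood of $0$. Thus $L=0$.

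For large $\Rp y$, the solution $\pm u_\e$ is a translate of $U$, so $u_\e(y+i\pi)=-u_\e(y)$. The two symmetries hold on the convex sets $D_\e\cap(-D_\e)$ and $D_\e\cap(D_\e-i\pi)$, respectively. They provide the extension.
\end{proof}

Put $y=i\pi/2+\e z$. The function $u_\e$ is odd in $z$ and holomorphic on an annulus $C<|z|<\pi/\e-C$. Let $\phi$ be the part of its Laurent series with negative powers. By Liouville's theorem,
\begin{equation}\label{per}
u_\e=\phi+H_s\phi,\qquad H_s\phi(z)=\sum_{j\ne0}(-1)^j\phi(z+i\pi j/\e),
\end{equation}
where the terms $j$ and $-j$ are summed together.

For large $R$, we work in the Banach algebra of series $\sum_{k,n\in\Z}c_{k,n}z^{-k}e^{in\tau}$ with norm $\sum|c_{k,n}|R^{-k}$. Let $\Pi_-$ be the projection onto negative powers of $z$. Let $\mathcal W$ be the closed span of the $z^{-k}\sin n\tau$ with $k,n\ge1$ odd. For odd $k$,
\[
H_sz^{-k}=\frac1{(k-1)!}\,\pa_z^{k-1}\Big(\frac{\e}{\sinh\e z}-\frac1z\Big).
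\]
This function is odd in $z$, holomorphic in $s=\e^2$, and $O(|\e|^k)$ on $|z|\le1/|\e|$, uniformly in $k$. Therefore, on $\mathcal W$, the operator $H_s$ is holomorphic in $s$ for $|s|<1/(4R^2)$, and its norm is $O(|s|R^2)$. The negative part of \eqref{KGs} is
\begin{equation}\label{K}
\mathcal K(s,\phi):=(\pa_z^2-\pa_\tau^2)\phi-(1+s)\Pi_-g(\phi+H_s\phi)=0,
\end{equation}
understood coefficient by coefficient. This is a regular perturbation of the inner equation of \cite{GGSZ}. At $s=0$ it asks for a convergent Laurent solution of that equation. For the link between such convergence and Stokes constants in an ordinary differential equation, see \cite{BGLP}.

\subsection{The fixed point argument}

Equation \eqref{K} is overdetermined, but its linear part has a left inverse. Write $\phi=\phi_0+\psi$, where $\phi_0=-2\sqrt2\,iz^{-1}\sin\tau$. Write $\psi=\psi_1+\psi_\perp$ for the splitting into the first and the higher harmonics. Let $\LL$ act as $\pa_z^2-6z^{-2}$ on the first harmonic, and as $\pa_z^2+n^2-1$ on the harmonic $n\ge3$.

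\begin{lemma}
There is an operator $\mathcal G$ on $\mathcal W$, preserving each harmonic, such that $\mathcal G\LL\psi=\psi$ whenever $\psi,\LL\psi\in\mathcal W$. Its norm is $O(R^2)$ on the first harmonic and $O(R)$ on the higher ones.
\end{lemma}

\begin{proof}
On the first harmonic, $\LL z^{-k}=(k-2)(k+3)z^{-k-2}$ and $k$ is odd. We invert this formula and put $\mathcal Gz^{-1}=0$.

For $n\ge3$, let $\mu^2=n^2-1$ and $\beta_k=k(k+1)/(\mu R)^2$. Let $c_k$ and $d_k$ be the coefficients of $(R/z)^k\sin n\tau$ in $\psi$ and $\LL\psi$. Then
\[
c_1=\mu^{-2}d_1,\qquad c_{k+2}+\beta_kc_k=\mu^{-2}d_{k+2}.
\]
If $\beta_k\le1$, express $c_k$ through $d_1,\dots,d_k$ by forward iteration. If $\beta_k>1$, iterate backward and use the boundedness of $(c_k)$ to get
\[
c_k=\mu^{-2}\sum_{j\ge0}\frac{(-1)^jd_{k+2j+2}}{\beta_k\beta_{k+2}\cdots\beta_{k+2j}}.
\]
These formulas define $\mathcal G$. A given $d_m$ enters each $c_k$ with a factor at most $\mu^{-2}$. There are $O(\mu R)$ indices with $\beta_k\le2$, and over the other indices the factors decrease geometrically. So the norm is $O(R/\mu)$.
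\end{proof}

Write $\mathcal K(s,\phi_0+\psi)=\LL\psi+\mathcal N(s,\psi)$. The map $\mathcal N$ contains no derivatives of $\psi$ and is holomorphic with values in $\mathcal W$. Since $\pa_z^2\phi_0+(\phi_0^3/3)_1=0$ and $(\phi_0^2\psi_1)_1=-6z^{-2}\psi_1$,
\[
\mathcal N(0,\psi)_1=\big(\phi_0^2\psi_\perp+\phi_0\psi^2+\tfrac13\psi^3+f(\phi)\big)_1,\qquad
\mathcal N(0,\psi)_\perp=\big(\tfrac13\phi^3+f(\phi)\big)_\perp .
\]
Let $T_s=-\mathcal G\mathcal N(s,\cdot)$ and $\|\psi\|_*=\|\psi_1\|+R^{1/4}\|\psi_\perp\|$. We have $\|T_0(0)\|_*=O(R^{-7/4})$. On the ball $\|\psi\|_*\le R^{-3/2}$,
\[
\|(DT_0\,\chi)_1\|\le C\|\chi_\perp\|+CR^{-1/2}\|\chi\|,\qquad \|(DT_0\,\chi)_\perp\|\le CR^{-1}\|\chi\|.
\]
So $T_0$ has Lipschitz constant $O(R^{-1/4})$ there. Fix $R$ large. For $|s|<\delta$, with $\delta$ small, $T_s$ is a contraction of this ball. Its fixed point $\psi(s)$ is holomorphic in $s$.

For the breathers of Lemma \ref{L:ext}, (G1) gives $\|u_\e-\e\omega v^h\sin\tau\|_{\ell_1}\le CR^{-3}$ on $|z|=R/2$. By Cauchy estimates, their negative parts satisfy $\|\phi-\phi_0\|\le CR^{-3}+O(s_j)$, where $s_j=\e_j^2$. They solve \eqref{K}, so $\phi=\phi_0+\psi(s_j)$ for large $j$. Each coefficient of $\mathcal K(s,\phi_0+\psi(s))$ is holomorphic in $|s|<\delta$ and vanishes at the points $s_j\to0$. Hence it vanishes identically.

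For $0<|s|<\delta$, define $u$ by \eqref{per} from $\phi_0+\psi(s)=\sum_k\varphi_k(\tau;s)z^{-k}$. By the maximum principle, $\|u\|_{\ell_1}=O(1/R)$ outside the discs of radius $R$ about $i\pi\Z/\e$. Consider a Fourier coefficient of $(\pa_z^2-\pa_\tau^2)u-(1+s)g(u)$. By \eqref{K} it extends across these discs. It is also antiperiodic and decays as $|\Rp y|\to\infty$, so it is zero. Thus $u=\e V_s$ solves \eqref{KGs}, where
\[
V_s=i\sum_{k\text{ odd}}s^{(k-1)/2}\varphi_k(\tau;s)\frac{\pa_y^{k-1}\sech y}{(k-1)!}.
\]
Cauchy estimates show that $V_s$ and $\pa_y^2V_s$ are holomorphic in $s$ in the norm $\sup_{y\in\R}e^{|y|}\|\cdot\|_{\ell_1}$. By the equation, so is $\pa_\tau^2V_s$. The same formula gives the expansion in $e^{-y}$. Finally, $V_{s_j}=u_{\e_j}/\e_j$ is real and tends to $v^h\sin\tau$. This proves Theorem \ref{T:family}. \qed

\section{Continuation to the elliptic regime: Proof of Theorem \ref{T:main}(2,3)}\label{S:elliptic}

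Let $s=-\kappa^2$ with $0<\kappa<1$, and put $\lambda=1-\kappa^2$ and $u=i\kappa v$. Equation \eqref{KGs} becomes
\begin{equation}\label{ell}
-\pa_y^2v+A^2v=\lambda\mathsf N(v),\qquad \mathsf N(v)=\kappa^{-3}\big(h(\kappa v)-\kappa v\big).
\end{equation}
Here $A$ multiplies $\sin n\tau$ by $\nu_n=(1+(n^2-1)/\kappa^2)^{1/2}\ge n$. We write $\nu=\nu_3$. Note that $\nu=k$ exactly when $s=-8/(k^2-1)$.

In $X=X_{1/2}$, equation \eqref{ell} is equivalent to
\[
v=\Phi_\kappa(v):=\tfrac\lambda2A^{-1}e^{-|\cdot|A}*\mathsf N(v).
\]
The map $\Phi$ is real-analytic in $(\kappa,v)$, even in the stronger target norm
\begin{equation}\label{strong}
\sup_ye^{|y|}\big(\|v(y)\|_{H^2}+\|\pa_yv(y)\|_{H^1}\big).
\end{equation}
In particular $D_v\Phi$ is compact on $X$.

On bounded sets, $\Phi_\kappa=\Phi_0+O(\kappa^2)$ in $C^1$, again with target norm \eqref{strong}, where $\Phi_0(v)=\frac16e^{-|\cdot|}*\Pi_1[v^3]\sin\tau$. The fixed point $v^h\sin\tau$ of $\Phi_0$ is nondegenerate, because the decaying kernel of $-\pa_y^2+1-6\sech^2y$ is spanned by the odd function $\pa_yv^h$. Therefore, for $\|f\|_r<B$ and $0<\kappa<\kappa_1(r,B)$, there is a unique solution $v_\kappa$ in a fixed neighborhood of $v^h\sin\tau$. It is nondegenerate and analytic in $(\kappa,f)$, and it equals $v^h\sin\tau+O(\kappa^2)$ in the norm \eqref{strong}. We call it the \emph{local branch}.

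\subsection{An analytic obstruction}

\begin{lemma}\label{L:tail}
Let $\kappa$, $f$ and a solution $v\in X$ depend analytically on a parameter. Near each value of the parameter, and for each non-integer $\beta\in(1,\nu)$, we have for $y\ge0$
\[
v=\sum_{k<\beta}v_ke^{-ky}+O(e^{-\beta y}),\qquad \mathsf N(v)=\sum_{3\le k<\beta+2}b_ke^{-ky}+O(e^{-(\beta+2)y}).
\]
The sums run over odd $k$. The coefficients and the remainders, in the corresponding weighted $H^2(\T)$ norms, are analytic in the parameter. Moreover,
\[
v_1=\mathsf a\sin\tau,\qquad \mathsf a=\frac\lambda2\int_\R e^y\,\Pi_1\mathsf N(v)\,dy,\qquad i\kappa v_k=(i\kappa\mathsf a)^kU_k|_{s=-\kappa^2}.
\]
\end{lemma}

\begin{proof}
For $3\le k<\nu$, convolution with $\frac12A^{-1}e^{-|\cdot|A}$ sends $e^{-k|y|}$ to
\[
(A^2-k^2)^{-1}\big(e^{-k|y|}-kA^{-1}e^{-|y|A}\big).
\]
It preserves even remainders $O(e^{-\beta|y|})$, up to a multiple of $e^{-|y|}\sin\tau$. So an expansion of $\mathsf N(v)$ to order $\beta<\nu$ gives one of $v$ to order $\beta$. As $\mathsf N$ is odd and $O(v^3)$, this gives an expansion of $\mathsf N(v)$ to order $\beta+2$. Start from $\mathsf N(v)\in X_{3/2}$ and iterate. Each of the finitely many steps is analytic in the parameter. The last identity follows from \eqref{rec}, whose divisors do not vanish for $3\le k<\nu$.
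\end{proof}

Since $\int_0^\infty\cosh(\zeta y)e^{-ky}dy=k/(k^2-\zeta^2)$, the function
\[
\Xi(\zeta)=\cos\frac{\pi\zeta}2\int_0^\infty\cosh(\zeta y)\,\Pi_3\mathsf N(v)\,dy
\]
extends holomorphically to $|\Rp\zeta|<\nu+2$. We define $\Lambda=\Xi(\nu)$. By Lemma \ref{L:tail}, $\Lambda$ is analytic along every analytic family of solutions. When $\nu=k$ is an odd integer, only $b_k$ contributes, and
\begin{equation}\label{res}
\Lambda=\pm\tfrac\pi4\,\Pi_3b_k=\pm\tfrac\pi4\,\kappa^{k-3}\mathsf a^k\mathcal A_k(f).
\end{equation}

Let $\mathcal Z$ be the set of $f\in\FF_r$ for which $\Lambda$ vanishes identically on the local branch. In the ball $\|f\|_r<B$, this is the common zero set of the analytic functions $f\mapsto\Lambda(\kappa,f)$, $0<\kappa<\kappa_1(r,B)$. Hence $\mathcal Z$ is closed.

\begin{lemma}\label{L:EZ}
$\overline\EE\subset\mathcal Z$.
\end{lemma}

\begin{proof}
Let $f\in\EE$. By local uniqueness, $v_\kappa=V_{-\kappa^2}$ for small $\kappa$. Integrating \eqref{ell} by parts gives, for small $\zeta$,
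\[
\lambda\,\Xi(\zeta)=(\nu^2-\zeta^2)\cos\frac{\pi\zeta}2\int_0^\infty\cosh(\zeta y)\,\Pi_3v_\kappa\,dy .
\]
Since $v_\kappa$ is a series in odd powers of $e^{-y}$, the product of the last two factors is entire. So $\Xi(\nu)=0$.
\end{proof}

\subsection{Compactness of positive solutions}

Assume (H). Let $\mathcal S$ be the set of solutions $(\kappa,v)\in(0,1)\times X$ with $v>0$ on $\R\times(0,\pi)$. For these, $\mathsf a>0$. Lemma \ref{L:tail} and Hopf's lemma then give $v\ge ce^{-|y|}\sin\tau$ on this strip, for some $c>0$. Such a bound is stable in the norm \eqref{strong}. Hence $\mathcal S$ is open in the set of all solutions, and it contains the local branch for small $\kappa$. Global branches of positive solutions in a strip go back to \cite{AT}. We need the following compactness statement.

\begin{lemma}\label{L:comp}
Let $(\kappa_j,v_j)\in\mathcal S$ and $\kappa_j\to\kappa<1$. If $\kappa>0$, a subsequence converges in $\mathcal S$. If $\kappa=0$, then $v_j\to v^h\sin\tau$ in $X$.
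\end{lemma}

\begin{proof}
The functions $w_j(x,\tau)=\kappa_jv_j(\kappa_jx,\tau)$ are positive decaying solutions of
\[
-\Delta w_j=\lambda_jh(w_j)\quad\text{in }\R\times(0,\pi),\qquad w_j=0\quad\text{on the boundary}.
\]
Since $\lambda_jh'(0)<1$, the method of moving planes \cite{Li,BCN} applies in both directions. It shows that $w_j$ is decreasing in $|x|$ and in $|\tau-\pi/2|$. So the maximum $M_j$ is attained at $o=(0,\pi/2)$. With $\mathsf H(w)=\int_0^wh$, conservation of the spatial Hamiltonian gives
\begin{equation}\label{ham}
\int_0^\pi\Big(\tfrac12(\pa_xw_j)^2-\tfrac12(\pa_\tau w_j)^2+\lambda_j\mathsf H(w_j)\Big)d\tau=0\qquad\text{for all }x.
\end{equation}

\emph{Step 1: $M_j$ is bounded.} The function $\chi=\sech x\sin\tau$ satisfies $-\Delta\chi\le2\chi$. Hence $\lambda_j\int h(w_j)\chi\le2\int w_j\chi$. As $h$ is superlinear, $h(w_j)$ and $w_j$ are bounded in $L^1$ on the unit disc about $o$. Along a subsequence, $\lambda_jh(w_j)$ converges weakly there to a measure. Let $m$ be its mass at $o$.

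If $\alpha m\ge4\pi$, comparison with the Green potential of the disc gives $\liminf w_j(z)\ge\frac m{2\pi}\log\frac1{|z-o|}$. By Fatou's lemma $\int e^{\alpha w_j}\to\infty$. This contradicts the lower bound in (H).

Thus $\alpha m<4\pi$. On a small disc about $o$, split $w_j$ into its Green potential and a nonnegative harmonic function. The latter is locally bounded. The Brezis--Merle inequality \cite[Theorem 1]{BM} bounds $\int e^{\alpha'w}$ for a Green potential $w$ when $\alpha'\|\Delta w\|_{L^1}$ stays below a constant less than $4\pi$. It applies with some $\alpha'>\alpha$. By the upper bound in (H), $h(w_j)$ is bounded in $L^q$ near $o$ for some $q>1$. Hence $M_j$ is bounded.

\emph{Step 2: uniform convergence.} Along a subsequence, $w_j\to w$ in $C^2_{\rm loc}$. By monotonicity, $w$ tends as $x\to\infty$ to a solution $w_\infty(\tau)\ge0$ of $-w_\infty''=\lambda h(w_\infty)$. From \eqref{ham},
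\[
\int_0^\pi\big(w_\infty h(w_\infty)-2\mathsf H(w_\infty)\big)d\tau=0.
\]
Since $h(w)/w$ is strictly increasing, $w_\infty=0$. Monotonicity now shows that $w_j\to w$ uniformly.

Suppose $\kappa>0$. Poincar\'e's inequality gives $\lambda_jh(M_j)/M_j\ge1$. Hence $w\ne0$, and $w>0$ by the maximum principle.

Suppose $\kappa=0$. Then $\int_0^\pi w\sin\tau\,d\tau$ is concave in $x$ and tends to $0$ at both ends. So $w=0$ and $M_j\to0$. The Green operator on the harmonics $n\ge3$ gives $w_j=\Pi_1[w_j]\sin\tau+O(M_j^3)$ in $H^1(\T)$, uniformly in $x$. Identity \eqref{ham} at $x=0$ becomes $8\kappa_j^2M_j^2=(1+o(1))M_j^4$. Thus $v_j$ is bounded and its higher harmonics tend to $0$. Its first coefficient solves $a''=a-a^3/4+o(1)$, with $a(0)\to2\sqrt2$ and $a'(0)=0$. Therefore $v_j\to v^h\sin\tau$ locally uniformly, and by monotonicity uniformly.

\emph{Step 3: convergence in $X$.} In both cases $v_j$ is small for large $|y|$, uniformly in $j$. We have $\|\mathsf N(v)\|_{L^2(\T)}\le C\|v\|_{L^\infty(\T)}^2\|v\|_{L^2(\T)}$, and $A^{-1}$ is uniformly bounded from $L^2$ to $H^1$. The integral equation gives $\|v_j\|_{X_{3/4}}\le C+\frac12\|v_j\|_{X_{3/4}}$. This bound, the uniform convergence and the integral equation give convergence in $X$.
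\end{proof}

\subsection{End of the proof}

We use analytic global continuation, due to Dancer \cite{Da} and Buffoni and Toland \cite[Chapter 9]{BT}. Consider a real-analytic equation on an open subset of $\R\times X$, whose derivative in $X$ is Fredholm of index zero. Every nondegenerate solution lies on a curve of solutions which can be reparametrized analytically near each parameter value. Either this curve is a closed loop, or it passes at most once through each nondegenerate solution and neither of its halves lies in a compact set of solutions.

\begin{proof}[Proof of Theorem \ref{T:main}(2)]
Let $f\in\mathcal Z$ satisfy (H), and continue the local branch inside $\mathcal S$. One half of the curve is the local branch, along which $\kappa\to0$. So the curve is not a loop. By Lemma \ref{L:comp}, $\mathcal S$ has no other points with small $\kappa$. On the other half $\kappa$ is therefore bounded away from $0$, and by Lemma \ref{L:comp} it comes arbitrarily close to $1$.

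The function $\Lambda$ vanishes on the local branch, hence on the whole curve. The curve meets $\kappa^2=8/(k^2-1)$ for every odd $k\ge5$. Since $\mathsf a>0$, \eqref{res} gives $\mathcal A_k(f)=0$ for all these $k$. The same holds for $\fsg$, which lies in $\EE$ and satisfies (H). By \eqref{Ak}, $f=\fsg$.

Only values $\kappa^2\le1/3$ were needed. Choose $M$ larger than the supremum of $\kappa\max v$ over the positive solutions for $\fsg$ with $\kappa\le3/4$, and let $r>M$. For $f$ close to $\fsg$ in $\FF_r$, the function $h(w)/w$ is strictly increasing on $(0,M]$. Moreover, no positive solution has $\kappa\le3/4$ and $\kappa\max v=M$. Otherwise Steps 2 and 3, applied along a sequence $f_j\to\fsg$, would produce such a solution for $\fsg$. We can thus repeat the argument in the open set $\{\kappa<3/4,\ \kappa\max|v|<M\}$. It shows that $\fsg$ is isolated in $\mathcal Z$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:main}(3)]
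Let $f\in\mathcal Z$ and $\|f\|_r<B$. If $\kappa_1$ is small, then $\mathsf a\ne0$ on the local branch. So \eqref{res} gives $\mathcal A_k(f)=0$ whenever $8/(k^2-1)<\kappa_1(r,B)^2$. By \eqref{Ak}, the coefficients $g_k$ for these $k$ are determined by the finitely many others.

The cubic nonlinearity satisfies (H), so $0\notin\mathcal Z$ by the preceding proof. Given $f$ and a bounded interval containing $0$, there is therefore a small $\kappa$ for which $\mu\mapsto\Lambda(\kappa,\mu f)$ is analytic on the interval and nonzero at $\mu=0$. Its zeros are isolated. Lemma \ref{L:EZ} completes the proof.
\end{proof}

\section{Polynomial nonlinearities: Proof of Theorem \ref{T:main}(1)}\label{S:poly}

Suppose that a polynomial $f$ is exceptional. Write
\[
2\int_0^ug=u^2P(u^2),\qquad P(w)=1-\tfrac16w+\cdots,\qquad D=\deg P .
\]
If $P$ has only one distinct root, then $P=(1-w/6D)^D$. In this case $h$ has positive coefficients and satisfies (H), which contradicts Theorem \ref{T:main}(2). So \emph{$P$ has at least two distinct roots}.

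From now on we use only this fact and the conclusion of Corollary \ref{C:poles}. All possible poles of the $U_{k,n}$ are rational numbers. For fixed $\delta$ and $D$, that conclusion is therefore a system of polynomial equations over $\Q$ in the coefficients of $f$. Having degree $D$ and at least two distinct roots is a Zariski open condition over $\Q$. By the Nullstellensatz, we may assume that the coefficients lie in a number field $\mathbb K\subset\C$. They need no longer be real.

We show first that a certain linear differential equation has reducible monodromy, and then that this is impossible. The same equation describes threshold amplitudes in field theory, whose vanishing is related to reflectionless potentials \cite{AKP}.

\subsection{A bound on the denominators}

In this subsection and the next, $|\cdot|$ is an absolute value of $\mathbb K$ above a large prime $p$, normalized by $|p|=1/p$. \emph{Integral} means of absolute value at most $1$. The coefficients of $g$ and $P$ are integral. With $q=1/s$, the series $U$ solves
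\begin{equation}\label{qeq}
\LL U=(1+q)N(U),\qquad \LL=\pa_y^2-1-q(\pa_\tau^2+1).
\end{equation}
The eigenvalue of $\LL$ on $e^{-ky}\sin n\tau$ is $d_{k,n}=k^2-1+q(n^2-1)$. So each $U_{k,n}$ is regular at $q=0$.

\begin{lemma}\label{L:den}
For every $J$ there is $C$ such that, for every $E$ and all sufficiently large $p$, the coefficients of $q^0,\dots,q^E$ in $U_{k,n}$, $k\le Jp$, have absolute value at most $p^C$. They are integral for $k\le p$.
\end{lemma}

The point is that $C$ does not depend on $E$.

\begin{proof}
Call an odd order $k\in[3,Jp]$ \emph{critical} if $p\mid k^2-1$. The critical orders have the form $2ip\pm1$, and there are at most $J+1$ of them. At the other orders $k\ge3$, the $d_{k,n}$ are units in the ring of integral power series in $q$. This proves the last assertion.

We shall use the function $\ell(k)=\sum_{k'\text{ critical}}\lfloor k/k'\rfloor$, which is bounded by $J(J+1)$ for $k\le Jp$. If $k=\sum k_j$ with all $k_j<k$, then
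\begin{equation}\label{super}
\sum_j\ell(k_j)\le\ell(k),\qquad\text{with strict inequality if $k$ is critical.}
\end{equation}

\emph{Step 1: a solution with counterterms.} Put $e_{k,n}=q^{(k-n)/2}e^{-ky}\sin^n\tau$. Then
\[
e_{k,n}e_{k',n'}=e_{k+k',n+n'},\qquad \LL e_{k,n}=d_{k,n}e_{k,n}-n(n-1)e_{k,n-2}.
\]
We construct $\wt U=e_{1,1}+\sum_{k\ge3,\,n\le k}c_{k,n}(q)e_{k,n}$, with $k,n$ odd, and power series $\Phi_k(q)$, such that up to order $Jp$
\begin{equation}\label{counter}
\LL\wt U=(1+q)N(\wt U)-\sum_{k\text{ critical}}\Phi_k(q)\,e_{k,k}.
\end{equation}
At a non-critical order, solve the triangular system for $n=k,k-2,\dots,1$. This involves only division by units. At a critical order, put $c_{k,1}=0$ and use the coefficients of $e_{k,1},\dots,e_{k,k-2}$ to find $c_{k,3},\dots,c_{k,k}$ in turn. The coefficient of $e_{k,k}$ then defines $\Phi_k$. This involves division by at most $k!$, and $|k!|\ge p^{-J}$. By \eqref{super} and the ultrametric inequality, all Taylor coefficients of $c_{k,n}$ and $\Phi_k$ are bounded by $p^{J\ell(k)}\le p^C$, where $C=J^2(J+1)$.

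\emph{Step 2: the counterterms are negligible.} Call a quantity \emph{negligible} if it is $O(p^{-m})$ for every $m$ as $p\to\infty$. Put $\|\sum a_iq^i\|'=\sup_i|a_i|p^{-i}$. We show that $\|\Phi_k\|'$ is negligible, by induction along the finite list $k=2ip\pm1$.

Fix an odd $n\ge3$ and let $q_n=-(k^2-1)/(n^2-1)$. For large $p$ we have $|q_n|=1/p$, while the real number $1/q_n$ lies in $(-\delta,0)$. Consider the divisors $d_{k',n'}(q_n)$ with $3\le k'<k$. They are units if $k'$ is not critical. If $k'=2i'p\pm1$, such a divisor can vanish only if
\[
n'<n\qquad\text{and}\qquad \frac{k'^2-1}{k^2-1}=\frac{n'^2-1}{n^2-1}.
\]
The left side of this equality is a non-constant rational function of $p$, so the equality fails for large $p$. The numerator of the divisor is then a nonzero integer of size $O(p^4)$. Hence $|d_{k',n'}(q_n)|\ge p^{-4}$.

Compare \eqref{qeq} and \eqref{counter} at $q=q_n$. If the earlier counterterms have norm at most $\eta$, then by \eqref{super} the terms of order $k'<k$ in $U-\wt U$ are bounded by $\eta\,p^{(J+4)\ell(k')}$. By the induction hypothesis they are negligible, uniformly in $k'$.

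Now take the coefficient of $e^{-ky}\sin n\tau$ in \eqref{counter} at $q=q_n$. The left side vanishes, because $d_{k,n}(q_n)=0$. By Corollary \ref{C:poles} and \eqref{rec}, the corresponding coefficient of $N(U)$ vanishes too. Hence $\Phi_k(q_n)\Pi_n[\sin^k\tau]$ is negligible. Since $\Pi_n[\sin^k\tau]=\pm2^{1-k}\binom k{(k-n)/2}$ has absolute value at least $p^{-J}$, the number $\Phi_k(q_n)$ is negligible.

Fix $m$ and use this for $n=3,5,\dots,2m+1$. At the points $q_n$, the series $\Phi_k$ differs from its Taylor polynomial of degree $m-1$ by at most $p^{C-m}$. The numbers $q_n/p$ are distinct modulo $p$, so their Vandermonde determinant is a unit. It follows that $\|\Phi_k\|'\le p^{C-m}$ for large $p$. This completes the induction.

\emph{Step 3.} Compare \eqref{qeq} and \eqref{counter} once more, now in the norm $\|\cdot\|'$. We have $\|1/d_{k,n}\|'\le p$ at the critical orders and $\|1/d_{k,n}\|'\le1$ at the others. As before, $U-\wt U$ is negligible up to order $Jp$. So are its coefficients of $q^0,\dots,q^E$, and the lemma follows from Step 1.
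\end{proof}

\subsection{Reducibility of the monodromy}

Put $a=e^{-y+i\tau}/(2i)$ and $b=-e^{-y-i\tau}/(2i)$, and expand
\[
U=Q(a)+b\,\Psi(a)+O(b^2),\qquad Q=a+\cdots,\qquad \Psi=1+\cdots .
\]
Let $\theta=a\pa_a$ and $c=(1-q)/(1+q)$. Equation \eqref{qeq} gives $\theta^2Q=g(Q)$ and $(\theta^2+2c\theta+1)\Psi=g'(Q)\Psi$. Introduce
\[
u=Q(a),\qquad w=u^2,\qquad Z=\sqrt{P(w)}=1+\cdots,\qquad Y=uZ.
\]
Then $\theta u=Y$ and $\theta=2wZ\pa_w$. The function $\psi_c=a^c\Psi$ solves
\begin{equation}\label{schr}
\theta^2\psi=\big(\mu+g'(u)\big)\psi,\qquad \mu=c^2-1 .
\end{equation}
It is a Frobenius solution at the regular singular point $w=0$, and it is holomorphic in $c$ for $\Rp c>0$. Let $\mathcal C$ be the smooth projective curve with function field $\mathbb K(w,Z)$. As $g'(u)$ is a polynomial in $w$, equation \eqref{schr} is defined on $\mathcal C$. Write
\[
R=\frac{\theta\psi_c}{\psi_c}=c+\sum_{j\ge1}R_j(q)w^j=\sum_{i\ge0}\mu^iR^{(i)}(w).
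\]
This series satisfies $\theta R+R^2=\mu+g'(u)$.

\begin{lemma}\label{L:rat}
Every $R^{(i)}$ is a rational function on $\mathcal C$. For $\Rp c>0$, the continuation of $\psi_c$ along any loop in $\mathcal C$ avoiding the singularities of \eqref{schr} is a multiple of $\psi_c$.
\end{lemma}

\begin{proof}
Fix $J$ and $E$, and work modulo $q^{E+1}$. Each $R_j$ with $2j<Jp$ is a polynomial with integer coefficients in the coefficients of $Q$ and $\Psi$. Each of its monomials contains at most $J$ coefficients of order larger than $p$. By Lemma \ref{L:den}, the coefficients of $R_j$ are bounded by $p^{C'}$, where $C'=JC$.

We improve this bound to integrality. The Riccati equation has the form $2(j+c)R_j=B_j$, where $B_j$ is a polynomial in $R_1,\dots,R_{j-1}$ with integral coefficients. The factor
\[
j+c=\frac{j+1+q(j-1)}{1+q}
\]
is a unit unless $p\mid j+1$. In that case it is a unit times $q-q_*$, with $|q_*|=1/p$. Suppose then that $B_j$ is integral up to degree $E'\le E$ in $q$. The Taylor coefficients of $R_j$ satisfy
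\[
|R_{j,i-1}|\le\max\{1,|R_{j,i}|/p\},\qquad 1\le i\le E'.
\]
So $R_j$ is integral up to degree $E'-C'$. This loss occurs at most $J$ times, and $C'$ does not depend on $E$. Also, $\mu=-4q/(1+q)^2$ is an integral change of variable with integral inverse. We conclude that, for all $i$ and $J$ and all large $p$, the coefficients of $w^j$ in $R^{(i)}$ with $2j<Jp$ are integral.

We now argue by induction on $i$. First, $R^{(0)}=\theta Y/Y$ is rational on $\mathcal C$. For $i\ge1$, the Riccati equation gives
\begin{equation}\label{eta}
d\big(wP(w)R^{(i)}\big)=\eta_i:=\tfrac12Z\Big(\delta_{i1}-\sum_{0<l<i}R^{(l)}R^{(i-l)}\Big)dw .
\end{equation}
By the induction hypothesis, $\eta_i$ is a rational differential on $\mathcal C$. By the integrality just proved, its coefficient of $w^{lp-1}dw$ vanishes modulo $p$ for $l<J/2$. So the image of its reduction under the Cartier operator vanishes to order at least $J/2-1$ at the point $(w,Z)=(0,1)$. The poles of this image are no worse than those of $\eta_i$. If $J$ is large compared with their number and with the genus, the image is zero. Hence $\eta_i$ is exact modulo almost every prime of $\mathbb K$.

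A theorem of Andr\'e \cite{An}, see also \cite[Section 2]{CL}, states that a differential form on a smooth variety over a number field is exact if it is exact modulo almost every prime. We apply it to an affine open subset of $\mathcal C$. Thus $\eta_i$ is exact, and $R^{(i)}$ is rational.

Finally, the Wronskian of $\psi_c$ and its continuation along a loop is holomorphic in $c$. Since all the $R^{(i)}$ are single-valued, it vanishes to infinite order at $c=1$. So it vanishes identically.
\end{proof}

\subsection{Large values of the spectral parameter}

If $D=2$, the roots of $P$ are simple and $\eta_1=\frac12\sqrt P\,dw$ has a nonzero residue at infinity. This contradicts \eqref{eta} and Lemma \ref{L:rat}. So $D\ge3$.

Consider on $\mathcal C$ the differential $dx=dw/(2wZ)$, for which $\theta=\pa_x$. Its poles lie over $w=0$ and over the multiple roots of $P$. Its zeros are the points over $w=\infty$. The total angle of the flat metric $|dx|$ at a zero is $D\pi$ if $D$ is even, and $2D\pi$ if $D$ is odd. Let $n_p$ and $n_z$ be the numbers of poles and zeros, without multiplicity, and let $\mathsf g$ be the genus. Then
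\begin{equation}\label{euler}
2\mathsf g+n_p\ge3 .
\end{equation}
Indeed, if $P$ is a square, then $0$ and all the roots are poles. Otherwise there are two poles over $0$, and either $P$ has a multiple root or $\mathsf g\ge1$.

Fix $\arg c\in(-\pi/2,\pi/2)$ so that no trajectory of $\Rp(c\,dx)=0$ is closed or has both ends at zeros. This excludes only countably many values. By the structure theory of trajectories \cite[Chapter III]{St}, those issuing from the zeros then cut $\mathcal C$ into half-planes and strips, with exactly one zero on each boundary line. They divide a neighborhood of each zero into sectors of angle $\pi$, one for each boundary line through it. If there are $S$ strips and $H$ half-planes, Euler's formula gives
\[
2-2\mathsf g=(n_z+n_p)-(2S+H)+(S+H).
\]
By \eqref{euler}, $S>n_z$.

Near a zero, normalize $x$ to vanish there and put $\zeta=x^{2/D}$. Then $\zeta$ is a local holomorphic coordinate at $w=\infty$. Since $Y\sim\mathrm{const}\cdot x^{-1-1/D}$ and $\pa_x^2Y=g'(u)Y$,
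\[
x^2\big(g'(u)-1\big)=v(\zeta)=\sum_{i\ge0}v_i\zeta^i,\qquad v_0=\nu^2-\tfrac14,\qquad \nu=\tfrac32+\tfrac1D .
\]
With $\xi=cx$ and $\epsilon=c^{-2/D}$, equation \eqref{schr} reads
\begin{equation}\label{bessel}
\pa_\xi^2\psi=\big(1+\xi^{-2}v(\epsilon\xi^{2/D})\big)\psi .
\end{equation}

In each strip, take the straight segment joining the two zeros on its boundary. Remove from it the points within distance $T/|c|$ of its ends, where $T$ is large and fixed. On the remainder, $|c|^{-1}\int|g'(u)-1|\,|dx|=O(1/T)$ and $\Rp(cx)$ is monotone. So there are Liouville--Green solutions $e^{\pm cx}(1+O(1/T))$, with the corresponding bounds for their derivatives \cite[Chapter 6]{Ol}.

Expand $\psi_c$ in these two solutions. One of the two terms is at least as large as the other at the midpoint. Assign to the strip the end from which this term decreases. By Lemma \ref{L:rat}, the assignment does not depend on the branch of $\psi_c$. Since $S>n_z$, two strips are assigned to two different sectors at the same zero. Let $|c|\to\infty$ along a sequence for which these sectors are fixed.

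Normalize the Cauchy data of $\psi_c$, as a solution of \eqref{bessel} near this zero, to have norm one at a fixed point $\xi$. On two fixed rays, one in each of the two sectors, we obtain
\begin{equation}\label{decay}
|\psi_c(\xi)|\le Ce^{-\eta|\xi|},\qquad T\le|\xi|\le\eta|c|,
\end{equation}
for some $\eta>0$. A subsequence converges to a nonzero solution $\varphi_0$ of \eqref{bessel} with $\epsilon=0$, and $\varphi_0$ decays on both rays. We may take the sectors to be $|\arg\xi|<\pi/2$ and $|\arg\xi-m\pi|<\pi/2$, where $m\pi$ is positive and smaller than the total angle. Then $\varphi_0$ is a multiple of $\sqrt\xi K_\nu(\xi)$. The connection formula
\[
K_\nu(e^{im\pi}\xi)=e^{-im\pi\nu}K_\nu(\xi)-i\pi\frac{\sin m\pi\nu}{\sin\pi\nu}I_\nu(\xi)
\]
shows that $m\nu\in\Z$, that is, $2D\mid m(D+2)$. Since $\gcd(2D,D+2)=\gcd(4,D+2)$, this forces
\[
D\equiv2\pmod4,\qquad m=D/2 .
\]

It remains to exclude this case. We first show that $v_j\ne0$ for some odd $j<D$. Otherwise, the Frobenius recursion for $\pa_x^2Y=g'(u)Y$, which has no resonance below the order $\nu D>D$, shows that $x^{1+1/D}Y$ is even in $\zeta$ modulo $\zeta^D$. Since $\pa_xu=Y$, the same holds for $x^{1/D}u$. It then holds for $\zeta w$ and for $\zeta^DP(w)=\zeta^DY^2/w$. So $P$ contains no odd power of $w$, which contradicts $P'(0)=-1/6$.

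Let $j$ be the first odd index with $v_j\ne0$. Renormalize so that $\psi_c(\xi_0)=\varphi_0(\xi_0)\ne0$ at some point $\xi_0$. Let $\Gamma$ be the path formed by the two rays and a connecting arc. Then $\psi_c$ has an asymptotic expansion $\sum\epsilon^i\varphi_i$ on $\Gamma$, where for $i\ge1$
\begin{equation}\label{pert}
\varphi_i''-(1+v_0\xi^{-2})\varphi_i=\sum_{l=1}^iv_l\,\xi^{2l/D-2}\varphi_{i-l},\qquad \varphi_i(\xi_0)=0,
\end{equation}
and $\varphi_i$ decays exponentially on both rays. To see this inductively, consider $\epsilon^{-i}(\psi_c-\sum_{l<i}\epsilon^l\varphi_l)$. It solves an equation with the left side of \eqref{pert} and a uniformly exponentially decaying right side. It vanishes at $\xi_0$, and by \eqref{decay} it is exponentially small at $|\xi|=\eta|c|$. Variation of constants shows that it decays exponentially, uniformly in $c$, and that it converges.

By \eqref{pert}, $\varphi_i=0$ for odd $i<j$. For $i=j$ the right side is therefore $v_j\xi^{2j/D-2}\varphi_0$. Multiplying by $\varphi_0$ and integrating gives $\int_\Gamma\xi^{2\varsigma-1}K_\nu(\xi)^2d\xi=0$ for $\varsigma=j/D$. On the other hand, $K_\nu(e^{im\pi}\xi)=\pm K_\nu(\xi)$, and the Mellin transform of $K_\nu^2$ gives
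\[
\int_\Gamma\xi^{2\varsigma-1}K_\nu(\xi)^2d\xi=\big(e^{2\pi im\varsigma}-1\big)\,2^{2\varsigma-3}\,\frac{\Gamma(\varsigma+\nu)\Gamma(\varsigma)^2\Gamma(\varsigma-\nu)}{\Gamma(2\varsigma)} .
\]
This holds for $\Rp\varsigma>\nu$, and then for all $\varsigma$ by analytic continuation. At $\varsigma=j/D$ the first factor is $-2$. The number $\varsigma-\nu=(j-1)/D-3/2$ is not an integer, because $j-1$ is even and $D/2$ is odd. So the integral is not zero. This contradiction proves Theorem \ref{T:main}(1). \qed

\section{Breathers of arbitrary amplitude: Proof of Theorem \ref{T:generic}}\label{S:generic}

For $f\in\FF_r$, every breather lies on the stable and unstable manifolds of $0$, and so decays exponentially \cite[Corollary 9.4 and the proof following it]{GGSZ}. It is thus enough to prove the statement about $\mathcal X$. We use a transversality argument of Kupka--Smale type. The main point is Lemma \ref{L:rank} below.

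With $\tau=\omega t$, the equation on $\R\times\T$ is
\[
L_\omega u=N(u),\qquad L_\omega=\pa_x^2-\omega^2\pa_\tau^2-1 .
\]
Put $\gamma_n=(1-n^2\omega^2)^{1/2}$ for $|n|\omega<1$, and $\vartheta_n=(n^2\omega^2-1)^{1/2}$ for $|n|\omega>1$. Let $H^m_\beta$ be the space of $\phi$ with $e^{\pm\beta x}\phi\in H^m(\R\times\T)$, and let $L^2_\beta=H^0_\beta$. If $\beta>0$ differs from all the $\gamma_n$, the symbol $(i\xi\pm\beta)^2+n^2\omega^2-1$ has modulus at least $c(1+|\xi|+|n|)$. Hence
\begin{equation}\label{carl}
\|\phi\|_{H^{m+1}_\beta}\le C\|L_\omega\phi\|_{H^m_\beta}\qquad\text{for }\phi\in L^2_\beta,
\end{equation}
locally uniformly in $\omega$. In particular, an exponentially decaying breather lies in $H^2_\beta$ for small $\beta$.

\subsection{The linearized equation}

Fix a breather $u\in H^2_{\beta_0}$, and $\beta\in(0,\beta_0)$ different from all the $\gamma_n$. Put $W=N'(u)=O(e^{-\beta_0|x|})$ and $L=L_\omega-W$. Multiplication by $W$ is compact from $H^1_\beta$ to $L^2_\beta$. By \eqref{carl}, the kernel $\mathcal K$ of $L$ in $L^2_\beta$ is finite-dimensional.

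\begin{lemma}\label{L:rank}
The polynomials $\Delta$ in the span of $u^5,u^7,\dots$ for which $L\phi=\Delta(u)$ has a solution $\phi\in L^2_\beta$ form a subspace of infinite codimension.
\end{lemma}

\begin{proof}
\emph{Step 1: the tails.} Suppose that $u=O(e^{-bx})$ in $H^1\times L^2$ as $x\to+\infty$. Then $N(u)=O(e^{-2bx})$, and variation of constants gives
\[
u=\sum_{\gamma_n<3b/2}c_ne^{-\gamma_nx+in\tau}+O(e^{-3bx/2}).
\]
Iterate until a nonzero term appears or $b>1$. If no term with $n\ne0$ appears, then $u=c_0e^{-x}+O(e^{-(1+\eta)x})$ for some $\eta>0$. Each difference $u(x,\tau+\tau')-u(x,\tau)$ then decays faster than all the free modes, and it solves a linear equation with a decaying potential. Integration from $+\infty$ and a contraction estimate show that it vanishes for large $x$. By uniqueness for the evolution in $x$, it vanishes everywhere. This is impossible for a breather. So, after a translation in $\tau$,
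\begin{equation}\label{tail}
u=Ae^{-\gamma_kx}\big(\cos k\tau+O(e^{-\eta x})\big)\quad\text{as }x\to+\infty,\qquad A>0,\quad k\ge1.
\end{equation}
A formula of the same type holds at $-\infty$, with its own constants and phase.

\emph{Step 2: scattering solutions.} Let $G$ act on the $n$-th harmonic by convolution with
\[
-\frac{e^{-\gamma_n|x|}}{2\gamma_n},\qquad \frac{|x|}2\qquad\text{or}\qquad \frac{i\,e^{-i\vartheta_n|x|}}{2\vartheta_n},
\]
according as $|n|\omega$ is smaller than, equal to, or larger than $1$. Then $L_\omega G=I$. The operator $G$ gains one derivative locally and produces at most linear growth, so $WG$ is compact on $L^2_\beta$. Consider the finite sums
\[
\chi_0=\sum_na_ne^{i\vartheta_nx}\cos n\tau,\qquad n\omega>1,\quad n\text{ an odd multiple of }k .
\]
For $\chi_0$ in a subspace of finite codimension, $(I-WG)\varrho=W\chi_0$ has a solution $\varrho\in L^2_\beta$. Then $\chi=\chi_0+G\varrho$ satisfies $L\chi=0$. On each half-line, $G\varrho$ is the sum of three parts:
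\begin{itemize}
\item a series $\sum_{|n|\omega>1}c_n^\pm e^{-i\vartheta_n|x|+in\tau}$ with $(c_n^\pm)\in\ell^2$;
\item terms affine in $x$, in the harmonics with $|n|\omega=1$;
\item a remainder which decays exponentially in $L^2(\T)$.
\end{itemize}

If $L\phi=\Delta(u)$ with $\phi\in L^2_\beta$, integration by parts gives $\iint\Delta(u)\chi=0$. It is therefore enough to prove that this integral can vanish for all our polynomials $\Delta$ only if $\chi_0=0$.

\emph{Step 3: a Mellin transform.} Suppose that it vanishes for all of them. It then vanishes for $\Delta_z(u)=\sgn(u)|u|^z$ with $0<\Rp z<1$. Indeed, by a cutoff near $0$ and Weierstrass' theorem, our polynomials approximate $\Delta_z$ on the range of $u$ in the norm $\sup|\Delta(u)|/|u|^{\Rp z/2}$.

Fix a harmonic $n$ as in $\chi_0$. Take $z=\epsilon+i\vartheta_n/\gamma_k$ and let $\epsilon\downarrow0$. By \eqref{tail}, treating separately the set where $|\cos k\tau|<e^{-\eta x/2}$,
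\[
\Delta_z(u)=A^ze^{-\gamma_kzx}\Delta_z(\cos k\tau)+O(e^{-\eta x/4})\qquad\text{in }L^2(\T),\quad x\ge0,
\]
uniformly in $\epsilon$. A similar formula holds for $x\le0$, with some rate $\gamma>0$ in place of $\gamma_k$.

The remainders and the affine terms contribute $O(1)$ to $\iint\Delta_z(u)\chi$. So do all the waves $e^{-i\vartheta_m|x|}$, because they produce factors $1/(\gamma z+i\vartheta_m)$ and $\Ip z>0$. These waves include $\chi_0$ on the left half-line. The only unbounded contribution comes from the $n$-th term of $\chi_0$ on the right half-line. With $j=n/k$, it equals
\[
\frac{4a_nA^z}{\gamma_k\epsilon}\int_0^{\pi/2}\cos^z\tau\,\cos j\tau\,d\tau
=\frac{4a_nA^z}{\gamma_k\epsilon}\cdot\frac{\pi\,2^{-z-1}\,\Gamma(z+1)}{\Gamma(1+\frac{z+j}2)\,\Gamma(1+\frac{z-j}2)} .
\]
The last factor has a nonzero limit, because the limit of $z$ is not real. Hence $a_n=0$.
\end{proof}

\subsection{The dimension count}

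Choose $r_j\uparrow r$. Let $\mathcal B_j$ be the set of triples $(f,\omega,u)$ such that $f\in\mathcal X$, $u$ solves $L_\omega u=N(u)$, and
\[
1/j\le\omega\le j,\qquad \|u\|_{H^2_{1/j}}\le j,\qquad \sup|u|\le r_j,\qquad \|\pa_\tau u\|_{L^2}\ge1/j .
\]
These sets contain all exponentially decaying breathers. Each is closed in $\mathcal X\times\R\times H^1$. On $\mathcal B_j$, the pair $(\omega,u)$ stays in a compact set, where convergence in $H^1$ implies uniform convergence. So the projection of $\mathcal B_j$ to $\mathcal X$ is a closed map.

Fix $(f,\omega,u)\in\mathcal B_j$, and take $\beta<1/j$, $L$ and $\mathcal K$ as above. Let $\pi$ be the $L^2$-orthogonal projection onto $\mathcal K$. Choose a space $\mathcal P$ of our polynomials, of dimension $\dim\mathcal K+2$, which meets the subspace of Lemma \ref{L:rank} only at $0$.

\begin{lemma}\label{L:lip}
There is a closed neighborhood $\mathcal V$ of $(f,\omega,u)$ in $\mathcal B_j$ such that any two triples in $\mathcal V$ with $f_1-f_2\in\mathcal P$ satisfy
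\[
\|f_1-f_2\|\le C\big(|\omega_1-\omega_2|+\|\pi(u_1-u_2)\|\big).
\]
\end{lemma}

\begin{proof}
Otherwise there are two sequences of triples converging to $(f,\omega,u)$, with $0\ne\Delta=f_1-f_2\in\mathcal P$ and $|\omega_1-\omega_2|+\|\pi(u_1-u_2)\|=o(\|\Delta\|)$. Put $d=\|\Delta\|+\|u_1-u_2\|_{H^1_\beta}$ and $\phi=(u_1-u_2)/d$. Then
\[
L_{\omega_1}\phi=\wt W\phi-d^{-1}\Delta(u_2)+d^{-1}(\omega_1^2-\omega_2^2)\pa_\tau^2u_2 ,
\]
where $\wt W\to W$ uniformly. The last term tends to $0$ in $L^2_\beta$.

Along a subsequence, $\phi\rightharpoonup\phi_*$ in $H^1_\beta$ and $\Delta/d\to\Delta_*\in\mathcal P$. In the limit, $L\phi_*=-\Delta_*(u)$ and $\pi\phi_*=0$. The choice of $\mathcal P$ gives $\Delta_*=0$, and then $\phi_*=0$. So the right side above tends to $0$ in $L^2_\beta$. By \eqref{carl}, $\phi\to0$ in $H^1_\beta$. This contradicts the definition of $d$.
\end{proof}

Let $\mathcal Y\subset\mathcal X$ be the projection of $\mathcal V$. It is closed. By Lemma \ref{L:lip}, its intersection with any translate of $\mathcal P$ is a Lipschitz image of a subset of $\R\times\mathcal K$. This intersection therefore has Lebesgue measure zero in the translate. Hence $\mathcal Y$ is nowhere dense and Haar null.

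By separability, countably many neighborhoods $\mathcal V$ cover each $\mathcal B_j$. Countable unions of Haar null sets are Haar null \cite{HSY}. So the nonlinearities with an exponentially decaying breather form a meagre, Haar null subset of $\mathcal X$. This proves Theorem \ref{T:generic}. \qed

\end{document}
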